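# Planes in Minkowski 4-space: joint equidistribution for every non-square discriminant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aka, Andritsch and Wieser attached a CM point and three closed geodesics to each definite rational plane of discriminant $D$ in $\mathbb Z^{3,1}$. They proved joint equidistribution for odd square-free $D$ satisfying a congruence condition at a fixed prime, and conjectured that this condition is unnecessary. We prove their conjecture. We also remove the hypotheses that $D$ be odd and square-free.

## 1. Introduction

### Previous results

Let $Y=\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H^2$ and $Y'=\mathrm{SL}_2(\mathbb Z[i])\backslash\mathbb H^3$. Aka, Andritsch and Wieser [AAW] define a probability measure $\nu_D^{joint}$ on $T^1Y'\times Y\times T^1Y\times T^1Y'$. For the planes $L$ of discriminant $D$, it records the position of $L$, the shapes of $L\cap\mathbb Z^4$ and $L^\perp\cap\mathbb Z^4$, and the shape of the lattice orthogonal to the Klein vector of $L$. To my knowledge, the best result is their main theorem.

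**Theorem** ([AAW, Theorem 1.2]). *Fix an odd prime $p$. Then $\nu_D^{joint}$ tends to the uniform measure as $D\to\infty$ through odd square-free integers for which $D$ or $-D$ is a non-zero square modulo $p$.*

They conjecture that the condition at $p$ can be omitted. Their theorem says nothing, for example, when $D$ runs over the products of the first $n$ odd primes.

Blomer, Brumley and Radziwiłł [BBR] replace splitting conditions by a zero-free region in related problems, and such a region would follow from the quasi-Riemann hypothesis announced in [OAI]. Their theorem concerns imaginary quadratic fields and two quaternionic factors over $\mathbb Q$, one of them compact. It does not cover the present problem, and we use neither result.

### New results

Put $\mathcal O=\mathbb Z[i]$ and $F=\mathbb Q(i)$. Let $V=\mathbb R^4$ carry the form $v_1^2+v_2^2+v_3^2-v_4^2$, the negative of the form in [AAW]. Put $V_-=\langle e_1,e_2\rangle$ and $V_+=\langle e_3,e_4\rangle$.

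We fix the plane and move the lattice. Let $X_1$ be the space of lattices in $V$ isometric to $\mathbb Z^4$. For a non-square integer $D>0$, let
$$\Omega_D=\{\Lambda\in X_1:\ \Lambda\cap V_-\text{ has rank 2 and Gram determinant }D\}.$$
This is a finite union of compact orbits of $T=\mathrm{SO}(V_-)\times\mathrm{SO}^+(V_+)$, one for each $\mathrm{SO}^+(\mathbb Z^4)$-class of oriented planes of discriminant $D$. A Haar measure on $T$ induces a volume on $\Omega_D$.

To $\Lambda\in\Omega_D$ we attach
$$M=\Lambda\cap V_-,\qquad N=\Lambda\cap V_+,\qquad K=\wedge^2\Lambda\cap(V_-\wedge V_+).$$
The Hodge star makes $K$ an $\mathcal O$-lattice of rank two. It is the lattice orthogonal to the Klein vector. Put $x_1=\Lambda$. Rescaling $M,N,K$ as in §2 gives
$$x_2,x_3\in X_{\mathbb R}=\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z),\qquad x_4\in X_{\mathbb C}=\mathrm{SL}_2(\mathbb C)/\mathrm{SL}_2(\mathcal O).$$

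**Theorem 1.** *As $D\to\infty$ through all non-square integers, the image of the normalized volume on $\Omega_D$ under $(x_1,x_2,x_3,x_4)$ tends to the Haar probability measure on $X_1\times X_{\mathbb R}\times X_{\mathbb R}\times X_{\mathbb C}$.*

**Theorem 2** (the conjecture of [AAW]). *The measures $\nu_D^{joint}$ tend to the uniform measure as $D\to\infty$ through all odd square-free integers.*

Theorem 1 weights the orbits by volume, while Theorem 2 weights them equally. Both follow from Theorem 5, which treats individual packets. The results are unconditional, but give no rate of convergence.

### Method

A prime $p\equiv3\pmod4$ that does not divide $D$ splits in $\mathbb Q(\sqrt D)$ or in $\mathbb Q(\sqrt{-D})$. If a fixed such prime exists, we follow the joining argument of [AAW] and [AES]. Otherwise $D$ has many prime factors, and we use two new arguments.

- Each of these primes gives an involution of $\Omega_D$ that fixes $x_2,x_3,x_4$ and moves $x_1$ along a Hecke correspondence. Averaging over the involutions separates $x_1$ from the other coordinates.
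- The principal genus of $\mathbb Z[\sqrt{-D}]$ acts on $\Omega_D$ and fixes $x_3$. Its orbits have only about the square root of the size of $\Omega_D$. A relative form of Linnik's basic lemma shows that $x_4$ equidistributes on most of them.

The passage from counting close pairs to equidistribution is Linnik's method [Li, ELMV2]. Related counts appear in [Kh, WY], and [KWY] applies the method to rank-one tori in definite quaternary spaces. Pinsker's inequality is used for a similar purpose in [Rü].

### Quoted results

We use the class number formula, Siegel's bound, genus theory, the Howe–Moore theorem, and the uniqueness of the odd unimodular lattice of signature $(3,1)$. We also use the following three results. Here $G=\mathrm{PGL}_2(\mathbb C)$.

**(A) Duke's theorem in adelic form** [ELMV1, Theorem 4.6]. Consider homogeneous toral sets in $\mathrm{PGL}_2(\mathbb Q)\backslash\mathrm{PGL}_2(\mathbb A)$ whose discriminants tend to infinity. Every weak-* limit of their invariant probability measures is a probability measure invariant under $\mathrm{SL}_2(\mathbb A)$.

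**(B) Spectral gap** ([GJ]; see also [Sa, COU]). There are $c>0$ and a compactly supported probability measure $\beta$ on $G$ such that $\|\beta*f\|_2\le(1-c)\|f\|_2$ for all congruence subgroups $\Gamma\le\mathrm{PGL}_2(\mathcal O)$ and all $f\in L^2_0(G/\Gamma)$. Moreover, let $T_q$ be the average over sublattices with quotient $\mathcal O/q$. Its norm on $L^2_0(G/\mathrm{PGL}_2(\mathcal O))$ tends to $0$ as $q\to\infty$.

**(C) Joinings** [EL, Theorem 1.4 and Corollary 1.5]. Let each $\mathbf G_j$ be $\mathrm{SL}_2$ or $\mathrm{Res}_{F/\mathbb Q}\mathrm{SL}_2$. Let $\mathbb Z^2$ act on $\mathbf G_j(\mathbb R\times\mathbb Q_p)/\mathbf G_j(\mathbb Z[1/p])$ through a proper diagonalizable homomorphism, with eigenvalues that are positive at $\infty$ and powers of $p$ at $p$. Then every ergodic joining of the Haar measures is a translate of the Haar measure on an orbit of a finite-index subgroup of $\mathbf L(\mathbb R\times\mathbb Q_p)$, for some $\mathbb Q$-group $\mathbf L\le\prod\mathbf G_j$. It is the product measure if all its projections to pairs of factors are product measures.

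## 2. Lattices and packets

### Coordinates

Let $\mathcal A=\mathbb C\times\mathbb C$, which we also view as the algebra of diagonal matrices. Write $\zeta^\sigma=(\zeta_2,\zeta_1)$ and $\mathrm{Nm}\,\zeta=\zeta_1\zeta_2$. Let $A$ be the diagonal subgroup of $\mathrm{SL}_2(\mathbb C)$, and let $A^1$ be its maximal compact subgroup.

Embed $V_-$ in $\mathcal A$ by $(v_1+iv_2,v_1-iv_2)$, and $V_+$ by $(v_3-v_4,v_3+v_4)$. On both planes the quadratic form becomes $\mathrm{Nm}$. Identify $\wedge^2V$ with $\mathfrak{sl}_2(\mathbb C)$ by
$$e_1\wedge e_2\mapsto\mathrm{diag}(1,-1),\qquad e_3\wedge e_4\mapsto\mathrm{diag}(i,-i),\qquad v\wedge v'\mapsto\begin{pmatrix}0&\zeta_1\\ \zeta_2&0\end{pmatrix},$$
where $v\in V_-$, $v'\in V_+$ and $\zeta=vv'\in\mathcal A$. Through $\zeta$ we regard $K$ as a lattice in $\mathcal A$.

For $y\in\mathfrak{sl}_2(\mathbb C)$, the scalar $y^2$ has real part $\langle y,y\rangle$ and imaginary part $y\wedge y$. This gives the usual isomorphism $\mathrm{SO}^+(V)\cong G$, with $G$ acting by conjugation. Under it, $T$ is the image of $A$. Conjugation by $t\in\mathcal A^\times$ multiplies $\zeta$ by $t/t^\sigma$.

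For an $\mathcal O$-lattice $x\subset\mathbb C^2$, put
$$\mathcal W(x)=\{y\in\mathcal O+(1+i)\mathrm{End}(x):\ \mathrm{tr}\,y=0\}.$$
In a basis of $x$, its elements are the matrices
$$\begin{pmatrix}a&(1+i)b\\(1+i)c&-a\end{pmatrix},\qquad a,b,c\in\mathcal O.\tag{1}$$
So $\mathcal W(x)$ is unimodular for the form $y\cdot y'=\frac12\mathrm{tr}(yy')$.

The lattice $\wedge^2\mathbb Z^4$ is the $\mathcal O$-span of the Pauli matrices. These lie in $\mathcal W(x_0)$ for $x_0=\mathcal O(1,1)+\mathcal O(1+i,0)$. Both lattices are unimodular, so they are equal.

By elementary divisors, $\wedge^2\Lambda$ determines $\Lambda$. Also, $\mathcal W(x)$ determines $x$ up to homothety: its nilpotent elements, divided by $1+i$, generate the ring $\mathrm{End}(x)$. Hence the equation
$$\wedge^2\Lambda=\mathcal W(x)$$
identifies $X_1$ with $G/\mathrm{PGL}_2(\mathcal O)$. Each $\Lambda$ has two representatives $x\in X_{\mathbb C}$.

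**Lemma 3.** *Let $v\in\mathcal W=\mathcal W(x)$ be primitive, with $n=v^2\ne0$, and put $K_v=v^\perp\cap\mathcal W$. Then $K_v$ has Gram determinant $\pm n$, and $K_v^*/K_v\cong\mathcal O/n$. Given $v$ and $K_v$, there are $O_\varepsilon(|n|^\varepsilon)$ possibilities for $\mathcal W$.*

*Proof.* By unimodularity, $y\mapsto y\cdot v$ induces $\mathcal W/(K_v\oplus\mathcal Ov)\cong\mathcal O/n$. This gives the determinant. Orthogonal projection identifies the same quotient with $K_v^*/K_v$.

Thus $\mathcal W$ is generated by $K_v$, $v$ and $v/n+y$, where $y$ generates $K_v^*/K_v$ and $y^2\in-1/n+\mathcal O$. Any other such generator is $ry$ with $r^2\equiv1\pmod n$. This congruence has $O_\varepsilon(|n|^\varepsilon)$ solutions. ∎

### Packets

Put $\delta=(\sqrt D,-\sqrt D)\in\mathcal A$, and consider the fields
$$E=F[\delta],\qquad E_-=\mathbb Q[i\delta],\qquad E_+=\mathbb Q[\delta].$$
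A lattice $\Lambda$ belongs to $\Omega_D$ exactly when $\delta$ is a $\mathbb Z$-primitive element of $\wedge^2\Lambda$. In that case $\wedge^2M=\mathbb Z\delta$ and $\wedge^2N=\mathbb Zi\delta$.

Define $\lambda\in\mathcal O$, with $0\le\arg\lambda<\pi/2$, by requiring $\delta/\lambda$ to be $\mathcal O$-primitive in $\wedge^2\Lambda$. Then $\lambda^2\mid D$, and no rational prime divides $\lambda$. By Lemma 3, $K$ has Gram determinant $\pm D/\lambda^2$. We can therefore define
$$x_2=D^{-1/4}M,\qquad x_3=D^{-1/4}N,\qquad x_4=\big(\lambda/(2\sqrt D)\big)^{1/2}K.$$

Suppose that $\delta$ preserves an $\mathcal O$-lattice $x$, with matrix $\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$. Put $\kappa(x)=\gcd(2a,b,c)$. The multiplier ring of $x$ is
$$R(x)=\{r\in\mathcal A:rx\subset x\}=\mathcal O+\mathcal O\,\frac{\delta+a}{\kappa}.$$
It is the $\mathcal O$-order of $E$ of discriminant $4D/\kappa^2$, and $\kappa R(x)\subset\mathcal O[\delta]$. There are $D^{o(1)}$ such orders.

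The lattices with multiplier ring $R$ are the $\mathcal A^\times$-multiples of the invertible ideals of $R$. By the class number formula and Siegel's bound for $E_\pm$, those in $X_{\mathbb C}$ form finitely many compact $A$-orbits, of total volume
$$D^{1+o(1)}|\kappa|^{-2}.\tag{2}$$

**Lemma 4.** *Let $\Lambda\in\Omega_D$ and $\wedge^2\Lambda=\mathcal W(x)$.*

1. *The lattices $M,N,K$ are stable under $i\delta,\delta,\delta/\lambda$ respectively.*
2. *Both $\kappa(x)$ and $\kappa(K)$ are multiples of $\lambda$ that divide $2\lambda$.*
3. *The multiplier rings of $M$ and $N$ in $E_-$ and $E_+$ have discriminants of absolute value at least $D/|\lambda|^4$.*

*Proof.* A binary lattice with integral Gram matrix $\left(\begin{smallmatrix}a&b\\b&c\end{smallmatrix}\right)$ has the skew endomorphism $\left(\begin{smallmatrix}b&c\\-a&-b\end{smallmatrix}\right)$, whose square is $b^2-ac$. The skew maps for $\mathrm{Nm}$ are the multiples of $\delta$. This proves part 1.

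The Gram matrix of $K$ is primitive, because $K^*/K$ is cyclic. So $\kappa(K)=\lambda\gcd(a,2b,c)$ divides $2\lambda$. For $\kappa(x)$, write $\delta/\lambda$ in the form (1) with $\gcd(a,b,c)=1$. This proves part 2.

Let the integer $d$ divide every inner product on $M$. The map $\Lambda\to\mathrm{Hom}(M,\mathbb Z)$ is onto with kernel $N$, so $M\subset N+d\Lambda$. Taking wedges gives $(1-ki)\delta\in d\wedge^2\Lambda$ for some $k\in\mathbb Z$. Hence $d\mid(1-ki)\lambda$. Multiplying by $\bar\lambda$ and taking real parts gives $d\mid|\lambda|^2$. The same argument applies to $N$, and part 3 follows. ∎

A *packet* is the set of all $\Lambda\in\Omega_D$ with a given ring $R(x)$. For $0\neq l\in\mathcal O$, we have $\delta/l\in\mathcal W(x)$ if and only if $\delta/l\in\mathcal O+(1+i)R(x)$. So $R(x)$ determines both $\lambda$ and membership in $\Omega_D$. By (2), a packet has volume $D^{1+o(1)}|\lambda|^{-2}$.

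**Theorem 5.** *Let $\Omega\subset\Omega_D$ run through a sequence of packets with $D\to\infty$ and $|\lambda|=D^{o(1)}$. Under the normalized volume $\mathbb P$ on $\Omega$, the point $(x_1,x_2,x_3,x_4)$ equidistributes in $X_1\times X_{\mathbb R}\times X_{\mathbb R}\times X_{\mathbb C}$.*

*Deduction of Theorem 1.* Write $D=a^2+2b$ with $a,b\in\mathbb Z$. The matrix $\left(\begin{smallmatrix}a&(1-i)b\\1+i&-a\end{smallmatrix}\right)$ is primitive in $\mathcal W(\mathcal O^2)$ and conjugate to $\delta$. So some packet has $\lambda=1$.

The packets with $|\lambda|>D^\varepsilon$ therefore carry a proportion at most $D^{-2\varepsilon+o(1)}$ of the volume. Let $\varepsilon\to0$ slowly. Theorem 5 applies to every sequence of remaining packets, and hence to their convex combinations. ∎

*Deduction of Theorem 2.* Here $\lambda=1$ for all packets. The Klein map $v\wedge v'\mapsto[v,v']$ of [AAW] identifies $\wedge^2\mathbb Z^4$ with twice their ternary $\mathcal O$-lattice. So, up to a fixed change of coordinates in each factor, their four points are $(x,x_2,x_3,x_4)$ modulo compact groups, where $x\in X_{\mathbb C}$ lies over $\Lambda$.

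Their classes of planes are the $A$-orbits in the preimage of $\Omega_D$ in $X_{\mathbb C}$. The measure $\nu_D^{joint}$ is the image of the average of the invariant probability measures on these orbits.

All orbits over one packet have the same stabilizer $A\cap R^\times$. Hence this average is a convex combination of lifts of packet measures. Each lift is invariant under the deck transformation of $X_{\mathbb C}\to X_1$, which fixes $x_2,x_3,x_4$. So the lifts equidistribute by Theorem 5. ∎

We have avoided the assertion in [AAW, §3] that the periods depend only on $D$. They can depend on the packet. For $D=5$, both $2(u^2+uv-v^2)$ and $u^2-5v^2$ occur as $N$, and their periods have ratio $3$.

From now on we fix a sequence as in Theorem 5. Put
$$\mathcal L=\{x\in X_{\mathbb C}:\ \delta x\subset x,\ \kappa(x)\mid2\lambda\},$$
with the measure $dx$ induced by a Haar measure on $A$. Its volume is $D^{1+o(1)}$.

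By Lemmas 3 and 4, $x_4$ maps $\Omega$ into $\mathcal L$ with fibres of size $D^{o(1)}$. It is equivariant for an isomorphism $T\to A$. Therefore
$$\text{the law of }x_4\text{ is at most }D^{-1+o(1)}\,dx.\tag{3}$$
The same bound holds for the law of a randomly chosen representative $x$ of $x_1$.

### The torus action

An adelic automorphism $h$ of the rational span of a lattice acts on that lattice as follows. Apply $h_p$ to each $p$-adic completion, and then apply $h_\infty^{-1}$. Rational elements act trivially.

Let $\mathbf H$ be the $\mathbb Q$-torus of pairs $h=(h_-,h_+)\in E_-^\times\times E_+^\times$ having the same norm $\nu$. It acts on $\mathbb Q\Lambda=\mathbb QM\oplus\mathbb QN$ by similitudes with multiplier $\nu$. For $h\in\mathbf H(\mathbb A)$, let $h\Lambda$ be the resulting lattice, rescaled to covolume one. It is odd and unimodular, so it lies in $X_1$.

The map $\nu^{-1}\wedge^2h$ fixes $\delta$ and $i\delta$, and multiplies $\zeta$ by the idele $u=h_-h_+/\nu$ of $E$. Since $uu^\sigma=1$, Hilbert's Theorem 90 gives an idele $t$ with $u=t/t^\sigma$. Thus, up to homothety in the first three entries,
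$$h:\ (x,M,N,K)\longmapsto(tx,\ h_-M,\ h_+N,\ uK).\tag{4}$$
Since $R(tx)=R(x)$, this action preserves each packet. It commutes with $T$, so it preserves $\mathbb P$. It factors through the compact group $\mathbf H(\mathbb A)/\mathbf H(\mathbb Q)\mathbb A^\times$.

## 3. An entropy criterion

We need a form of Linnik's method that allows both the measure to be random and the level to grow.

Give $G$ a right-invariant Riemannian metric. Let $B_\eta$ be the ball of radius $\eta$ about $1$, and let $\psi_\eta$ be the uniform probability measure on it. Let $X=G/\Gamma$ be a congruence quotient with Haar probability measure $m$. We identify absolutely continuous measures on $X$ with their densities.

For a signed measure $\tau$, let $\|\tau\|_*$ be the supremum of $|\tau(\varphi)|$ over all 1-Lipschitz functions with $|\varphi|\le1$. For a probability measure $\mu$, put
$$\mathrm{Col}_\eta(\mu)=\iint\#\{g\in B_{2\eta}:gx=x'\}\,d\mu(x)\,d\mu(x').$$

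**Proposition 6.** *Consider a sequence of congruence quotients $X$, numbers $\eta\to0$, and random probability measures $\mu$ on $X$ whose laws are $A$-invariant. If*
$$\mathrm{vol}(X)\,\mathbb E\,\mathrm{Col}_\eta(\mu)\le\eta^{6-o(1)},$$
*then $\mathbb E\|\mu-m\|_*\to0$.*

*Proof.* All implied constants are independent of $X$. Unfolding gives
$$\|\psi_\eta*\mu\|_2^2\le\frac{\mathrm{vol}(X)}{\mathrm{vol}(B_\eta)}\,\mathrm{Col}_\eta(\mu),\qquad \mathrm{vol}(B_\eta)\asymp\eta^6.$$
For a probability density $\rho$, put $\mathrm{Ent}\,\rho=\int\rho\log\rho\,dm$. By Jensen's inequality, $0\le\mathrm{Ent}\,\rho\le\log\|\rho\|_2^2$. Hence
$$\mathbb E\,\mathrm{Ent}(\psi_\eta*\mu)=o(\log\eta^{-1}).\tag{5}$$

Let $\bar\rho=(\rho+g\rho)/2$. Then $\mathrm{Ent}\,\rho-\mathrm{Ent}\,\bar\rho$ is the mean of the relative entropies of $\rho$ and $g\rho$ with respect to $\bar\rho$. By Pinsker's inequality,
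$$\mathrm{Ent}\,\rho-\mathrm{Ent}\,\bar\rho\ge\tfrac18\|g\rho-\rho\|_1^2.\tag{6}$$

*Step 1: almost invariance.* Fix $u=u(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ and $0<r<\frac12$. Let $n$ be maximal with $r^n\ge\sqrt\eta$. Put $u_k=u(r^kz)$, and define
$$\rho_n=\psi_\eta*\mu,\qquad\rho_{k-1}=\tfrac12(\rho_k+u_k\rho_k)\quad(1\le k\le n).$$
Summing (6) over $k$ and using (5), we find a non-random $k$ with $\mathbb E\|u_k\rho_k-\rho_k\|_1^2=o(1)$.

Let $a=\mathrm{diag}(r^{-k/2},r^{k/2})$, so that $au_ka^{-1}=u$. Then $a\rho_k$ is the convolution of $a\mu$ with a probability measure supported on
$$\{u(z'):|z'|\le2r|z|\}\cdot aB_\eta a^{-1}.$$
This set lies within distance $O_z(r+\sqrt\eta)$ of the identity. So $\|a\rho_k-a\mu\|_*\ll_z r+\sqrt\eta$. Since $a\mu$ has the same law as $\mu$,
$$\mathbb E\|u\mu-\mu\|_*=\mathbb E\|ua\mu-a\mu\|_*\ll_z r+o(1).$$
As $r$ is arbitrary, the left side tends to $0$. The same holds for lower triangular unipotents. These two families generate $G$, and $\|g\tau\|_*\ll_g\|\tau\|_*$. Therefore
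$$\mathbb E\|g\mu-\mu\|_*\to0\qquad\text{for every }g\in G.\tag{7}$$

*Step 2: spectral gap.* Fix $g\in G$ and smooth compactly supported probability densities $\psi,\psi'$ on $G$. Put $\rho=\psi*\mu$ and $\omega=g\psi-\psi$. Convolution with $\psi'$ takes bounded functions to Lipschitz functions, so
$$\|g\rho-\rho\|_1=\|\omega*\mu\|_1\le\|\psi'*\omega-\omega\|_{L^1(G)}+O_{\psi'}(\|\omega*\mu\|_*).$$
Since $\int\omega=0$, the last term tends to $0$ in mean, by (7) and dominated convergence. Shrinking the support of $\psi'$ gives $\mathbb E\|g\rho-\rho\|_1\to0$.

Now $\|g\sqrt\rho-\sqrt\rho\|_2^2\le\|g\rho-\rho\|_1$. By (B),
$$c\,\mathbb E\|\sqrt\rho-m(\sqrt\rho)\|_2\le\int\mathbb E\|g\sqrt\rho-\sqrt\rho\|_2\,d\beta(g)\longrightarrow0.$$
As $\|\sqrt\rho\|_2=1$, it follows that $\mathbb E\|\rho-1\|_1\le2\,\mathbb E\|\sqrt\rho-1\|_2\to0$. Finally, $\|\rho-\mu\|_*\le\varepsilon$ when $\psi$ is supported in $B_\varepsilon$. ∎

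## 4. A relative basic lemma

Let $\mathcal C$ be the group, under multiplication, of lattices $\mathfrak c\subset V_-$ with covolume $\sqrt D$ and multiplier ring $\mathbb Z[i\delta]$. Let $d\mathfrak c$ be its Haar probability measure.

The group $\mathcal C$ is a union of $h_D=D^{1/2+o(1)}$ orbits of $A^1$, which we call *circles*. Through $\mathrm{Nm}|_{\mathfrak c}$, the circles correspond to the proper classes of primitive positive forms of discriminant $-4D$. The group acts on $\mathcal L$ by $x\mapsto\mathfrak cx$.

Put $\eta=D^{-1/200}$ and $B=\{g\in\mathrm{SL}_2(\mathbb C):\|g-1\|\le C\eta\}$, where $C$ is any fixed constant.

**Proposition 7.** *We have*
$$\int_{\mathcal L}\int_{\mathcal L}\#\{g\in B:gx=x'\}\,dx\,dx'\le D^{2+o(1)}\eta^6,\tag{8}$$
$$\int_{\mathcal C}\int_{\mathcal L}\#\{g\in B:gx=\mathfrak cx\}\,dx\,d\mathfrak c\le D^{1+o(1)}\eta^6.\tag{9}$$

The proof occupies this section.

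### 4.1. Preliminaries

**Square roots.** In $\mathbb Z$ or $\mathcal O$, let $f^2$ be the largest square dividing $\gcd(n,b)$. Then
$$\text{the solutions of }c^2\equiv b\ (\mathrm{mod}\ n)\text{ lie in }O_\varepsilon(|n|^\varepsilon)\text{ classes modulo }n/f.\tag{10}$$
To see this, work at one prime, with valuation $v$. If $v(b)\ge v(n)$, the condition is $v(c)\ge v(n)-v(f)$. Otherwise $c/f$ is a square root of a unit modulo $n/f^2$, and there are $O(1)$ of these.

Applying (10) to the middle coefficient of a reduced form shows that, for $1\le Y\le D$,
$$\#\{\text{circles whose form has minimum}\le Y\}\le D^{o(1)}\sum_{f^2\mid D}f\cdot\frac Y{f^2}\le YD^{o(1)}.\tag{11}$$

**Diagonal maps.** Let $x\in\mathcal L$ and $S\in\mathcal A$. If $Sx\subset\mathfrak cx$, then $S\mathfrak c^{-1}\subset R(x)$. Since $2\lambda R(x)\subset\mathcal O[\delta]$, we obtain
$$Sx\subset\mathfrak cx\quad\Longrightarrow\quad2\lambda S\in\mathcal O\mathfrak c=\mathfrak c\oplus i\mathfrak c.\tag{12}$$
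The sum is orthogonal for the Euclidean metric on $\mathcal A$, and non-zero vectors of $\mathfrak c$ have length $\gg1$. If also $0<\|S\|\le2$, then $\mathfrak c$ has minimum $D^{o(1)}$, and there are $D^{o(1)}$ choices for $S$. So (11) gives
$$\int_{\mathcal C}\#\{s\in A:\ \|s\|\le2,\ sx=\mathfrak cx\}\,d\mathfrak c\le D^{-1/2+o(1)}.\tag{13}$$

Diagonal $g$ therefore contribute at most $D^{1/2+o(1)}$ to (9). They contribute at most $D^{1+o(1)}\eta^2$ to (8). Both amounts are acceptable.

### 4.2. Invariants of a collision

A *collision* is a pair $(x,g)$ with $x,gx\in\mathcal L$ and $g\in B\setminus A$. Its *class* is its orbit under $(x,g)\mapsto(tx,t'gt^{-1})$, where $t,t'\in A$. Put
$$\delta'=g^{-1}\delta g,\qquad P=2(\delta+\delta'),\qquad Q=2(\delta-\delta').$$
The matrices $P$ and $Q$ lie in $\mathcal W(x)$ and anticommute. They satisfy
$$P^2=16Dg_{11}g_{22}\ne0,\qquad Q^2=-16Dg_{12}g_{21},\qquad P^2+Q^2=16D.$$

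We have $Q\ne0$ because $g\notin A$. If $Q^2=0$, then $\ker Q$ would be an $F$-line in $Fx$ stable under $4\delta=P+Q$. This is impossible, as $D$ is not a square in $F$. Hence
$$1\le|Q^2|\ll D\eta^2.\tag{14}$$

Write $P=e'P_0$ and $Q=eQ_0$, with $P_0,Q_0$ primitive in $\mathcal W(x)$ and with $e,e'\in\mathcal O$ of argument in $[0,\pi/2)$. Put $n=P_0^2$ and $b=Q_0^2$. Let $f^2$ be the largest square dividing $\gcd(n,b)$. Then $f^2\mid16D$ and $e^2f^2\mid Q^2$.

Complete $P_0$ to a basis $P_0,Z$ of $Q_0^\perp\cap\mathcal W(x)$. By Lemma 3, this lattice has determinant $\pm b$. Over $F$ it is spanned by the orthogonal vectors $P_0$ and $P_0Q_0$, whose squares are $n$ and $-nb$. So, after multiplying $Z$ by a unit,
$$Z=P_0^{-1}(Q_0-c),\qquad c=-Z\cdot P_0\in\mathcal O.\tag{15}$$
Since $Z^2=(c^2-b)/n$ is integral, $c^2\equiv b\pmod n$.

**The data $(Q^2,e,e',c\bmod n)$ determine the class up to $D^{o(1)}$ possibilities.** Indeed, by Witt's theorem, some $s\in\mathrm{SL}_2(\mathbb C)$ conjugates $(P,Q)$ to a fixed pair depending only on $Q^2$. By (15) and Lemma 3, there are then $D^{o(1)}$ possibilities for $\mathcal W(sx)$, and hence for $sx$. Two collisions with the same $sx$ have $\mathrm{SL}_2(\mathbb C)$-conjugate triples $(x,\delta,\delta')$. They lie in the same class, because $A$ is the centralizer of $\delta$.

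Given $e$ and $f$, there are $O(D^2\eta^4|ef|^{-4})$ values of $Q^2$. For each, there are $D^{o(1)}$ values of $e'$ and, by (10), at most $D^{o(1)}|f|^2$ values of $c$. Thus
$$\#\{\text{classes with given }e,f\}\le D^{2+o(1)}\eta^4|e|^{-4}|f|^{-2}.\tag{16}$$

### 4.3. Proof of (8)

Let $(x,g)$ be a collision, and suppose that $t'gt^{-1}\in B$. The diagonal entries force $t'/t=1+O(\eta)$. The off-diagonal entries and (14) confine $t$ to a set of measure $O(\log D)$.

So each class contributes $O(\eta^2\log D)$. Summing (16) over $e$ and over $f^2\mid16D$ proves (8).

### 4.4. Proof of (9)

Put $k=\gcd(e,f)$. Since $k^2\mid16D$, it takes $D^{o(1)}$ values. The bound we want is $D^{97/100+o(1)}$.

**Collisions with $|k|>D^{1/10}$.** By (16), these form at most $D^{7/5+o(1)}$ classes. If a class contributes to (9), it contains a collision $(x_0,g_0)$ with $g_0x_0=\mathfrak c_0x_0$ for some $\mathfrak c_0$.

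Suppose that the collision $(tx_0,t'g_0t^{-1})$ is counted at $\mathfrak c$. Then $s=t'/t$ satisfies $\|s\|\le2$ and $sx_0=\mathfrak c\mathfrak c_0^{-1}x_0$. As in §4.3, $t$ lies in a set of measure $O(\log D)$. By (13), the class contributes at most $D^{-1/2+o(1)}$. The total is at most $D^{9/10+o(1)}$.

**Collisions with $|k|\le D^{1/10}$.** Group the triples $(\mathfrak c,x,g)$ counted in (9) into orbits of $A^1\times A$, acting by
$$(\mathfrak c,x,g)\mapsto(\theta\mathfrak c,\ tx,\ \theta tgt^{-1}).$$
The condition $\theta tgt^{-1}\in B$ confines $\theta$ to an arc of length $O(\eta)$, and $t$ to a set of measure $O(\log D)$. So each orbit contributes $O(h_D^{-1}\eta\log D)$. It suffices to prove
$$\#\{\text{orbits}\}\le D^{3/2+o(1)}\eta^5=D^{59/40+o(1)}.\tag{17}$$

Fix a base point $\mathfrak c$ on each circle, and represent each orbit by a triple having such a base point. Then $g\in A^1B$. Put
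$$S=gP=2(g\delta+\delta g)=4\sqrt D\,(g_{11},-g_{22})\in\mathcal A.$$
We have
$$|S_1|=4\sqrt D\,(1+O(\eta)),\qquad S_1S_2=-P^2=-16D(1+O(\eta^2)).\tag{18}$$
By (12), $\xi=2\lambda S$ lies in $\mathcal O\mathfrak c$. Also $k^2\mid\mathrm{Nm}\,\xi$.

*Claim.* At most $D^{o(1)}|k|^2$ orbits have given $(\mathfrak c,S,k)$.

The element $S$ determines $P^2$ and $Q^2$. So we may fix $e$, $e'$ and $R=R(x)$, at a cost of $D^{o(1)}$.

By (15), $(Q_0-c)x\subset P_0x$. Hence $4\delta'+ec=e'P_0-e(Q_0-c)$ maps $x$ into $P_0x$. Applying $g$ gives $(4\delta+ec)\mathfrak cx\subset(S/e')x$, that is,
$$(4\delta+ec)\,\mathfrak c\subset(S/e')R.$$
This condition no longer involves $x$. If another orbit with the same data has invariant $c^*$, subtraction gives $e(c-c^*)\mathfrak c\subset(S/e')R$. Multiplying by $x$ and applying $g^{-1}$ gives $e(c-c^*)x\subset P_0x$. Therefore $2e(c-c^*)P_0/n\in\mathcal W(x)$, and so $n\mid2e(c-c^*)$.

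Together with (10), this confines $c$ to $D^{o(1)}$ classes modulo $n/\gcd(f,2e)$. So there are at most $D^{o(1)}|k|^2$ values of $c$ modulo $n$. By §4.2, the same bound holds for the number of classes of $(x,g)$. Finally, if $(x,g)$ and $(tx,t'gt^{-1})$ have the same $S$, then $t'=t$, and the two triples lie in one orbit. This proves the claim.

It remains to count the points $\xi$. Choose a basis of $\mathfrak c$ in which $\mathrm{Nm}=\alpha u^2+2\beta uv+\gamma v^2$, with $\alpha$ coprime to $2D$. Then
$$\alpha\,\mathrm{Nm}=(\alpha u+\beta v)^2+Dv^2.$$
The conditions $k^2\mid\mathrm{Nm}\,\xi$ and $k^2\mid16D$ force $k\mid4(\alpha u+\beta v)$. So $\xi$ lies in a sublattice of $\mathcal O\mathfrak c$ that contains $k\mathcal O\mathfrak c$ and has covolume $\gg D|k|^2$.

Suppose first that the form on $\mathfrak c$ has minimum at least $D^{1/4}$. Then $\mathfrak c$ has a basis of vectors of length $O(D^{3/8})$. The sublattice has covering radius $O(D^{3/8+1/10})$, which is $O(\sqrt D\,\eta^2)$. The $O(\sqrt D\,\eta^2)$-neighbourhood of the region (18) has volume $O(D\eta\cdot D\eta^4)$. So there are at most $D^{1+o(1)}\eta^5|k|^{-2}$ points $\xi$. By the claim, these circles account for at most $h_DD^{1+o(1)}\eta^5$ orbits.

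By (11), there are at most $D^{1/4+o(1)}$ other circles. For each, $\mathcal O\mathfrak c$ has covolume $\asymp D$ and covering radius $O(\sqrt D)$, so there are at most $D^{1+o(1)}$ points $\xi$. By the claim, these circles account for at most $D^{1/4+1+1/5+o(1)}=D^{58/40+o(1)}$ orbits.

This proves (17), and with it Proposition 7. ∎

## 5. The marginals and the pair $(x_3,x_4)$

Expectations now refer to $\mathbb P$, and $\eta=D^{-1/200}$.

**Lemma 8.** *Each of $x_1,x_2,x_3$ equidistributes. Moreover, the law $\mu_1$ of $x_1$ satisfies*
$$\mathrm{Col}_\eta(\mu_1)\le D^{o(1)}\eta^6.\tag{19}$$

*Proof.* Estimate (19) follows from (8) and the sentence after (3). Proposition 6 then handles $x_1$.

For $x_2$ and $x_3$, it suffices to treat an arbitrary sequence of $\mathbf H(\mathbb A)$-orbits in the packets. Let $\chi$ be the quadratic idele class character attached to $F$.

The image of $h\mapsto h_\pm$ in $\mathbb A_{E_\pm}^\times/E_\pm^\times\mathbb A^\times$ is the kernel of $\chi\circ\mathrm N_{E_\pm/\mathbb Q}$, which has index two. It lies in this kernel because $\nu$ is a norm from both $E_+$ and $E_-$. It contains the kernel by class field theory, because $(\mathrm N_{E/E_-}t,\mathrm N_{E/E_+}t)\in\mathbf H(\mathbb A)$ for every idele $t$ of $E$.

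By (4), the law of $x_2$ or $x_3$ on an orbit is thus the projection of $(1+\chi\circ\det)\,\mu_{\rm tor}$, where $\mu_{\rm tor}$ is a homogeneous toral measure. The associated real torus is fixed, and the discriminant tends to infinity by Lemma 4. The function $\chi\circ\det$ is bounded, continuous and $\mathrm{SL}_2(\mathbb A)$-invariant. By (A), every limit is an $\mathrm{SL}_2(\mathbb R)$-invariant probability measure. ∎

**Proposition 9.** *The pair $(x_3,x_4)$ equidistributes in $X_{\mathbb R}\times X_{\mathbb C}$.*

*Proof.* Let $\mathbf U\le\mathbf H$ be the subtorus on which $h_+=1$. For $\Lambda\in\Omega$, let $\mu_\Lambda$ be the law of $x_4(h\Lambda)$, where $h$ is Haar-random in $\mathbf U(\mathbb A)/\mathbf U(\mathbb Q)$. By (4),
$$x_3(h\Lambda)=x_3(\Lambda),\qquad x_4(h\Lambda)=\mathfrak c_h\,x_4(\Lambda),\qquad\text{where }\mathfrak c_h=h_-\mathbb Z[i\delta]\in\mathcal C.$$

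Taking $h_-=s/s^\sigma$ shows that the image of the homomorphism $h\mapsto\mathfrak c_h$ contains all squares. By genus theory, this image has index $D^{o(1)}$ in $\mathcal C$. The invariance of $\mathbb P$, together with (3) and (9), gives
$$\mathbb E\,\mathrm{Col}_\eta(\mu_\Lambda)=\mathbb E\int\#\{g\in B_{2\eta}:gx_4=\mathfrak c_hx_4\}\,dh\le D^{o(1)}\eta^6.$$

The law of the random measure $\mu_\Lambda$ is $A$-invariant, because $T$ preserves $\mathbb P$ and commutes with $\mathbf U(\mathbb A)$. By Proposition 6, $\mathbb E\|\mu_\Lambda-m\|_*\to0$. So, for bounded Lipschitz functions $\Psi$ and $\varphi$,
$$\mathbb E[\Psi(x_3)\varphi(x_4)]=\mathbb E[\Psi(x_3)\mu_\Lambda(\varphi)]=\mathbb E[\Psi(x_3)]\,m(\varphi)+o(1).$$
Lemma 8 finishes the proof. ∎

## 6. Proof of Theorem 5

All four marginals equidistribute, so every weak-* limit is a probability measure.

The group $\mathrm{SO}^+(V_+)$ fixes $x_2$ and is mixing on the product of the other three spaces. An ergodic action and a trivial action have only the product joining. So, as in [AAW], it suffices to show that $(x_1,x_3,x_4)$ equidistributes.

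Every subsequence has a further subsequence falling under one of the following two cases.

### Case 1: each prime $p\equiv3\pmod4$ divides all but finitely many $D$

The number $r$ of such primes dividing $D$ tends to infinity. For each of them put $q_p=p^{v_p(D)}$. At least half of the $q_p$ are at most $D^{2/r}$. Fix $J$, and let $q_1,\dots,q_J$ be the largest $J$ of those that are at most $D^{2/r}$. Let $p_1,\dots,p_J$ be the corresponding primes. Then
$$q_j\to\infty,\qquad q_j=D^{o(1)}.$$

Let $\iota_j$ be the element $(-1,1)\in\mathbf H(\mathbb Q_{p_j})$. These elements act as commuting measure-preserving involutions of $\Omega$. In (4) we have $u=-1$ at $p_j$, so **$\iota_j$ fixes $M$, $N$ and $K$**.

Since $\delta/\delta^\sigma=-1$, the involution $\iota_j$ multiplies the completion of $x$ at $p_j$ by $\delta$. The Gaussian prime $p_j$ does not divide $2\lambda$, so $\delta$ is non-zero modulo $p_j$ on $x$, by Lemma 4. As $\det\delta=-D$, we get
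$$x/\iota_j\iota_lx\cong\mathcal O/q,\qquad q=q_jq_l,\quad j\ne l.$$

Let $X_q=G/\Gamma_0(q)$ be the space of pairs $x'\subset x$ with $x/x'\cong\mathcal O/q$, up to homothety. Its volume is $D^{o(1)}$. The law $\mu$ of $(x,\iota_j\iota_lx)$ on $X_q$ is $A$-invariant and projects to $\mu_1$. Hence $\mathrm{Col}_\eta(\mu)\le\mathrm{Col}_\eta(\mu_1)$. By (19) and Proposition 6, $\|\mu-m_{X_q}\|_*\to0$.

Let $\varphi$ be a real bounded Lipschitz function on $X_1$ with mean zero. Both projections $X_q\to X_1$ are $G$-equivariant, so $\varphi(x)\varphi(x')$ is Lipschitz uniformly in $q$. By (B),
$$\mathbb E[\varphi(\iota_j\Lambda)\varphi(\iota_l\Lambda)]=\mathbb E[\varphi(\Lambda)\varphi(\iota_j\iota_l\Lambda)]=\langle\varphi,T_q\varphi\rangle+o(1)=o(1).$$

Now let $\Psi$ be a measurable function of $(x_3,x_4)$ with $|\Psi|\le1$. It is invariant under every $\iota_j$. By the Cauchy–Schwarz inequality,
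$$\big|\mathbb E[\varphi(x_1)\Psi]\big|^2\le\mathbb E\Big(\frac1J\sum_{j=1}^J\varphi(\iota_j\Lambda)\Big)^2\le\frac{\|\varphi\|_\infty^2}J+o(1).$$
Since $J$ is arbitrary, $x_1$ is asymptotically independent of $(x_3,x_4)$. Proposition 9 completes this case.

### Case 2: a fixed prime $p\equiv3\pmod4$ divides no $D$

For odd square-free $D$, this case is covered by [AAW]. We adapt their argument.

Since $-1$ is not a square modulo $p$, the prime $p$ splits in $E_+$ or in $E_-$. We may assume that the sign is constant along the sequence. Let $h\in\mathbf H(\mathbb Q_p)$ have component $(p^2,p^{-2})$ in the split algebra and $1$ in the other.

Then $E\otimes\mathbb Q_p\cong F_p\times F_p$, and in (4) we may take $t=(p,p^{-1})$. So $h$ acts on $x$ by $t$ and on $K$ by $t^2$. It acts on $N$ by $t^2$ if $p$ splits in $E_+$, and trivially otherwise. Let $I=\{1,3,4\}$ in the first situation and $I=\{1,4\}$ in the second.

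*Lifting.* The space $\mathrm{SL}_2(\mathbb C\times F_p)/\mathrm{SL}_2(\mathcal O[1/p])$ parametrizes lattices in $X_{\mathbb C}$ together with a determinant-one basis of their $p$-adic completion. There is a similar space over $X_{\mathbb R}$.

Choose one of the two representatives $x$ of $x_1$ at random. Since $p\nmid2D$, the completion of each lattice indexed by $I$ is the direct sum of two eigenlines of $\delta$. Choose a determinant-one eigenbasis of each, ordered according to $F_p\times F_p$, independently and uniformly at random.

This lifts the law of $(x_j)_{j\in I}$ to the product of these larger spaces. The lift is invariant under a $\mathbb Z^2$-action that does not depend on $D$. One generator is a non-trivial element of $\mathrm{SO}^+(V_+)$. The other comes from $h$, and is $\mathrm{diag}(p,p^{-1})$ in the first factor and its square in the others. This action satisfies the hypotheses of (C).

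*Limits are joinings.* The fibres of the lift are compact, so every limit is a probability measure. Each of its marginals projects to Haar measure on the real quotient, by §5. Its image on each finite cover of level $p^n$ is therefore absolutely continuous. That image is also $\mathrm{SO}^+(V_+)$-invariant, so it is Haar measure by ergodicity. Thus every limit is a joining of Haar measures, and so are almost all of its ergodic components.

*The joinings are trivial.* Apply (C) to the projection of an ergodic component to two factors. The group $\mathbf L$ surjects onto both. By Goursat's lemma, its Lie algebra is either the full product or the graph of an isomorphism.

For the pairs $(1,3)$ and $(3,4)$, a graph is excluded by dimension. On the pair $(1,4)$, the real generator acts by $(a,a^2)$, where $a\ne1$ is a positive diagonal matrix. A graph normalized by this element would make $\mathrm{Ad}\,a$ conjugate to $\mathrm{Ad}\,a^2$, but their eigenvalues differ.

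So $\mathbf L$ is the full product, whose group of $(\mathbb R\times\mathbb Q_p)$-points has no proper subgroup of finite index. All projections to pairs are therefore product measures. By (C), the limit is the product measure.

If $I=\{1,3,4\}$, we are done. If $I=\{1,4\}$, keep $x_3$ as an additional coordinate of the lift. The $p$-adic generator fixes $x_3$ and is mixing on the product of the two lifted spaces. Hence $x_3$ is independent of $(x_1,x_4)$ in the limit.

This proves Theorem 5, and with it Theorems 1 and 2. ∎
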